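\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{iquest}[ithm]{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{construction}[lemma]{Construction}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Can}{\mathfrak C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bW}{\mathbf W}
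\newcommand{\bprod}{\prod\nolimits^{\infty}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\bcd}{bcd}

\begin{document}

\title[Prescribing bounded cohomology]{Prescribing the bounded cohomology\\
of finitely generated\\ and finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bounded cohomology, embedding theorems, rearrangement groups}
\subjclass[2020]{Primary: 20J06. Secondary: 20F65, 18G90}

\begin{abstract}
We determine all sequences that occur as the dimensions of the real
bounded cohomology of a finitely generated group: In every degree at
least~$2$, the dimension is finite or the continuum, and there is no other
restriction. Each such sequence is realised by a $3$-generated group that
contains a given countable group.

Every sequence with finite sum is realised by a finitely presented group.
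In particular, for each~$n\geq2$ there is a finitely presented group whose
bounded cohomology is the cohomology of the $n$-sphere.

We also embed every countable group into a $3$-generated group without
changing its bounded cohomology, or its semi-norm, in degrees at least~$3$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Bounded cohomology governs simplicial volume, quasimorphisms and group
actions on the circle, yet it is known in all degrees only for few groups.
Fournier-Facio, L\"oh and Moraschini~\cite{FLM} proved that both extreme
behaviours occur among non-amenable finitely generated, and even finitely
presented, groups: The spaces~$\HH^n_b(\Gamma;\R)$ can vanish for
all~$n\geq1$, in which case $\Gamma$ is called \emph{boundedly acyclic},
and they can have dimension~$|\R|$ for all~$n\geq2$. They asked which
sequences of semi-normed spaces arise from finitely generated or finitely
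presented groups. We show that, as far as dimensions are concerned,
everything between the two extremes occurs for finitely generated groups.

\subsection{Finitely generated groups with prescribed bounded cohomology}

By~\cite{FLM}, every countable group embeds into a $5$-generated boundedly
acyclic group. Monod obtained such embeddings from wreath
products~\cite{MonodF}. Wu, Wu, Zhao and Zhou showed that every finitely
generated group embeds into a $2$-generated boundedly acyclic simple group,
and every group of type~$F_n$ into a boundedly acyclic group of
type~$F_n$~\cite{WWZZ}. Between the extremes, the bounded cohomology of
Thompson's group~$T$ and of related groups is a polynomial ring on a class
of degree~$2$~\cite{binate,MonodF,MN,CFLM}.

Our first result replaces vanishing by an arbitrary sequence. We write
$\ell^\infty(d):=\R^d$ for~$d\in\N$ and
$\ell^\infty(\infty):=\ell^\infty(\N)$.

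\begin{ithm}[Finitely generated groups; Section~\ref{sec:real}]\label{i:fg}
Let $(d_n)_{n\geq2}$ be a sequence in~$\N\cup\{\infty\}$. Every countable
group embeds into a $3$-generated group~$\Gamma$ for which there are
bi-Lipschitz isomorphisms
\[ \HH^n_b(\Gamma;\R)\cong\ell^\infty(d_n)\qquad\text{for all $n\geq2$.}\]
\end{ithm}

Since always $\HH^0_b\cong\R$ and $\HH^1_b\cong0$, this settles the question
for finitely generated groups at the level of vector spaces:

\begin{icor}[All dimension sequences; Section~\ref{sec:real}]\label{i:dim}
A sequence of cardinals is of the form
$(\dim_\R\HH^n_b(\Gamma;\R))_{n\geq2}$ with $\Gamma$ finitely generated if
and only if each of its terms is finite or equal to~$|\R|$. Each such
sequence is realised by continuum many non-isomorphic $3$-generated groups.
\end{icor}

The two constant sequences $0$ and~$|\R|$ recover the two continuum families
of~\cite{FLM}, with $3$ generators in place of $5$ and~$8$.

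\subsection{Finitely presented groups with prescribed bounded cohomology}

There are only countably many finitely presented groups, so
Theorem~\ref{i:fg} cannot hold for them in general. It does hold whenever
the total dimension is finite.

\begin{ithm}[Finitely presented groups; Section~\ref{sec:real}]\label{i:fp}
Let $(d_n)_{n\geq2}$ be a sequence in~$\N$ with finitely many non-zero
terms. There is a finitely presented group~$\Gamma$ that contains a copy of
every finitely presented group and satisfies
\[ \HH^n_b(\Gamma;\R)\cong\R^{d_n}\qquad\text{for all $n\geq2$.}\]
\end{ithm}

The case of the zero sequence is~\cite[Corollary~5.2]{FLM}. Realisation
theorems for the ordinary homology of finitely presented groups go back to
Baumslag, Dyer and Miller~\cite{BDM}.

L\"oh~\cite{Loeh} studied the invariant
$\bcd\Gamma:=\sup\{n\mid\HH^n_b(\Gamma;\R)\not\cong0\}$. To our knowledge,
no discrete group with $0<\bcd\Gamma<\infty$ was known; the existence
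question is recorded, for instance, by Andritsch~\cite{Andritsch}.
Theorem~\ref{i:fp} gives:

\begin{icor}
For every $n\geq2$ there is a finitely presented group~$\Gamma$ with
$\bcd\Gamma=n$.
\end{icor}

\subsection{Embeddings that preserve bounded cohomology}

In degrees at least~$3$, finite generation places no restriction on the
semi-norms beyond those that come from countability:

\begin{ithm}[Isometric realisation; Section~\ref{sec:real}]\label{i:isom}
Every countable group~$G$ embeds into a $3$-generated group~$\Gamma$ such
that the restriction $\HH^n_b(\Gamma;\R)\to\HH^n_b(G;\R)$ is an isometric
isomorphism for all~$n\geq3$ and is surjective for~$n=2$.
\end{ithm}

\subsection{Method and related work}

To a list of actions $A_j\curvearrowright\Omega_j$ we associate a
Thompson-like group~$K$. It acts on a tree with a dense set of vertices, and
its local actions are the given ones. We then show:
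\begin{itemize}
\item The bounded cohomology of~$K$ is assembled from one contribution for
each member of the list.
\item The group~$K$ lies in a $3$-generated group with the same bounded
cohomology, and it is finitely presented for suitable finite lists.
\item For each $n\geq2$ there is a suitable action that contributes exactly
one class, in degree~$n$.
\end{itemize}

The groups~$K$ combine the kaleidoscopic groups of Duchesne, Monod and
Wesolek~\cite{DMW} with the rearrangement groups of Belk and
Forrest~\cite{BF}. Their closest relatives are Tarocchi's dendrite
rearrangement groups~\cite{Tarocchi}, which are of type~$F_\infty$ by work of
Perego and Tarocchi~\cite{PT}. The extension of local cocycles by means of
medians appears in~\cite{DMW} in degree~$2$, and in~\cite{BBFIPP} for graphs
of groups. Aligned chains are due to Bucher and Monod~\cite{BM}; Bargagnati
and Bogliolo applied them to groups acting on simplicial trees with almost
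prescribed local actions~\cite{BB}. Further sources are named where they are
used.

We do not classify the semi-normed spaces that occur, and for finitely
presented groups we only treat finite total dimension. This leaves:

\begin{iquest}
Is every computable sequence in~$\N\cup\{\infty\}$ realised, in the sense of
Theorem~\ref{i:fg}, by a finitely presented group?
\end{iquest}

\subsection*{Organisation of this article}

Section~\ref{sec:basic} fixes notation and lists the results that we quote.
The groups~$K$ are constructed in Section~\ref{sec:K}, and their bounded
cohomology is computed in Section~\ref{sec:coh}. Sections~\ref{sec:fg}
and~\ref{sec:fp} deal with finite generation and finite presentation.
Section~\ref{sec:spheres} provides the actions with a single class.
Theorems~\ref{i:fg}, \ref{i:fp} and~\ref{i:isom} are proved in
Section~\ref{sec:real}. The appendix contains the necessary condition of
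Corollary~\ref{i:dim}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic definitions}\label{sec:basic}

Groups are discrete, $\N=\{0,1,\dots\}$, and trivial real coefficients are
omitted from the notation. Our general reference is~\cite{Monod}.

\subsection{Banach complexes}

A \emph{Banach complex} is a cochain complex of Banach spaces in
non-negative degrees. Differentials, chain maps and contractions are
bounded in each degree. We write $\bprod_j$ for $\ell^\infty$-products.

\begin{rem}\label{rem:omt}
The open mapping theorem has the following consequences.
\begin{enumerate}
\item A quasi-isomorphism of Banach complexes induces bi-Lipschitz
isomorphisms in cohomology.
\item If $\HH^k(D)$ is finite-dimensional, then there is a constant~$c$ such
that each coboundary~$z\in D^k$ has a primitive of norm at most~$c\|z\|$.
Hence $\HH^k(\bprod_{j\in J}D)\cong\bprod_{j\in J}\HH^k(D)$ for every
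set~$J$.
\end{enumerate}
\end{rem}

For a complex~$M^\bullet$ of Banach $\Gamma$-modules, let
$\CC_b(\Gamma;M^\bullet)$ be the total complex of
$\CC^q_b(\Gamma;M^p)=\ell^\infty(\Gamma^{q+1};M^p)^\Gamma$ and let
$\HH^*_b(\Gamma;M^\bullet)$ be its cohomology. It is the limit of a spectral
sequence with $E_1^{p,q}=\HH^q_b(\Gamma;M^p)$, and short exact sequences of
complexes give long exact sequences. Since
$\CC^q_b(\Gamma;M)\cong\ell^\infty(\Gamma^q;M)$, an equivariant chain map
induces an isomorphism on~$\HH^*_b(\Gamma;\,\cdot\,)$ as soon as its mapping
cone has a contraction, equivariant or not.

For a non-empty $\Gamma$-set~$\Omega$, let $C^p(\Omega)$ be the module of
bounded alternating functions on~$\Omega^{p+1}$. The augmented complex
$\R\to C^\bullet(\Omega)$ has a contraction, so
$\HH^*_b(\Gamma;C^\bullet(\Omega))\cong\HH^*_b(\Gamma)$. An invariant
cocycle in~$C^n(\Omega)$ corresponds to its pull-back along an orbit map.

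\subsection{Boundedly acyclic kernels}

A group~$N$ has \emph{commuting $\Z$-con\-ju\-gates} if for each finitely
generated~$H\leq N$ there is a~$t\in N$ with $[H,t^kHt^{-k}]=1$ for
all~$k\geq1$.

\begin{thm}[{\cite[Theorem~1.3]{CFLM}}, building on~\cite{MonodF}]
\label{thm:ccc}
Groups with commuting $\Z$-conjugates are boundedly acyclic.
\end{thm}

Epimorphisms with boundedly acyclic kernel induce isomorphisms in bounded
cohomology~\cite{MR}. We need a version for families; compare~\cite{MN}.

\begin{lemma}\label{lem:infl}
Let $(\Lambda_j\to A_j)_{j\in J}$ be epimorphisms with kernels~$N_j$, and
let $Z_j$ be $A_j$-sets. If $\bigoplus_jN_j$ is boundedly acyclic, then the
inflation
\[ \bprod_j\CC_b\bigl(A_j;\ell^\infty(Z_j)\bigr)\to
   \bprod_j\CC_b\bigl(\Lambda_j;\ell^\infty(Z_j)\bigr) \]
is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Each $N_j$ is a retract of the direct sum. By Remark~\ref{rem:omt}, in each
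positive degree the bounded cocycles of~$N_j$ have primitives with a norm
bound that is independent of~$j$. The same then holds for the complexes
$\ell^\infty(\Lambda_j^{\bullet+1})^{N_j}$, which are homotopy equivalent
to~$\CC_b(N_j)$ with bounds depending only on the degree. Consider
\[ E^{a,b}:=\bprod_j
   \ell^\infty(A_j^{a+1}\times\Lambda_j^{b+1}\times Z_j)^{\Lambda_j}. \]
For fixed~$b$, this is a resolution of
$\bprod_j\CC^b_b(\Lambda_j;\ell^\infty(Z_j))$: A contraction inserts the
image of the first $\Lambda_j$-variable as an $A_j$-variable. For fixed~$a$,
it is an $\ell^\infty$-product of copies of the complexes
$\ell^\infty(\Lambda_j^{\bullet+1})^{N_j}$, because $A_j$ acts freely
on~$A_j^{a+1}\times Z_j$. So it is a resolution of
$\bprod_j\CC^a_b(A_j;\ell^\infty(Z_j))$. Thus both augmentations are
quasi-isomorphisms to the total complex. Their compositions with the
Alexander--Whitney map are the identity and the inflation, respectively.
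\end{proof}

In particular, bounded acyclicity is closed under extensions. Let $\cZ$ be
the class of groups that have a normal subgroup with commuting
$\Z$-conjugates and abelian quotient. This class consists of boundedly
acyclic groups and is closed under direct sums.

\subsection{Local actions}

\begin{defi}[Local action]
A \emph{local action}~$\bA=(A,\Omega)$ is an action, not necessarily
faithful, of a countable group~$A$ on a countable set~$\Omega$
with~$|\Omega|\geq3$. It has \emph{finite type} if $A$ is finitely presented
and acts on~$\Omega\times\Omega$ with finitely many orbits and finitely
generated stabilisers. We set
\[ D(\bA):=\CC_b\bigl(A;C^{\geq2}(\Omega)\bigr),\qquad
   \cH^n(\bA):=\HH^n\bigl(D(\bA)\bigr), \]
where $C^{\geq2}(\Omega)$ is the subcomplex of~$C^\bullet(\Omega)$ obtained
by replacing the terms of degree $0$ and~$1$ by zero.
\end{defi}

\begin{lemma}\label{lem:ss}
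If $A$ has finitely many orbits on~$\Omega\times\Omega$, then $\cH^*(\bA)$
is the limit of a spectral sequence with three columns
\[ E_1^{0,q}=\HH^q_b(A),\quad
   E_1^{1,q}=\bigoplus_\omega\HH^q_b(A_\omega),\quad
   E_1^{2,q}=\bigoplus_{\{\omega,\omega'\}}\HH^q_b(A_{\omega,\omega'})^-. \]
The sums run over the orbits of points and of $2$-element subsets. The
superscript denotes the $(-1)$-eigenspace of an element of~$A$ that
exchanges $\omega$ and~$\omega'$, and the whole space if there is no such
element. The row~$q=0$ is the complex $\R\to C^0(\Omega)^A\to C^1(\Omega)^A$.
\end{lemma}

\begin{proof}
Place $\R\to C^0(\Omega)\to C^1(\Omega)$ in the degrees $0,1,2$. The
coboundary $C^1(\Omega)\to C^2(\Omega)$ is a chain map from this complex
to~$C^{\geq2}(\Omega)$, whose cone is the contractible augmented complex.
The $E_1$-terms are given by the Eckmann--Shapiro lemma.
\end{proof}

\begin{example}\label{ex:three}
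If $|\Omega|=3$, then $C^{\geq2}(\Omega)$ is the sign representation, placed
in degree~$2$.
\begin{enumerate}
\item Let $\bS_2$ be the action of the trivial group on three points. Then
$\cH^*(\bS_2)$ is~$\R$, concentrated in degree~$2$.
\item For a countable group~$G$, let $\bA_G$ be the action
of~$G\times\Sym(3)$ on three points via the second factor. Then
$\cH^*(\bA_G)=0$, because the finite normal subgroup~$\Sym(3)$ has no
non-zero invariant vector in the sign representation.
\end{enumerate}
\end{example}

\subsection{Thompson groups}\label{ss:V}

Let $\Can=\{0,1\}^\N$. The \emph{cone} of a finite binary word~$u$ consists
of the sequences with prefix~$u$. Thompson's group~$V$ consists of the
homeomorphisms of~$\Can$ that are given by prefix replacements on a finite
partition into cones. If $U\subsetneq U'$ are clopen, then some~$t\in V$
supported in~$U'$ makes the sets~$t^kU$, $k\in\Z$, pairwise disjoint.

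Let $B$ be the stabiliser of~$0^\infty$ in~$V$. We identify the set~$I$ of
finite binary words with a $B$-orbit in~$\Can$ via $w\mapsto w10^\infty$.
The action on~$I$ is $k$-transitive for all~$k$. For finite $F\subset I$,
possibly empty, the pointwise stabiliser~$B_F$ is an iterated ascending
HNN-extension of~$V$~\cite[Theorem~9]{BHM}, and so it is finitely presented.
The subgroup~$B_F^0$ of elements that are trivial near~$F\cup\{0^\infty\}$
has commuting $\Z$-conjugates, and $B_F/B_F^0$ is abelian. Hence the local
action~$(B,I)$ has finite type, and $\cH^*(B,I)=0$ by Lemma~\ref{lem:ss}.

Let $\theta$ be an endomorphism of a group~$G$. An element of the
\emph{labelled Thompson group}~$V(G,\theta)$ is a finite family of
triples~$(u,g,u')$, where $g\in G$ and where the words~$u$, as well as the
words~$u'$, define a partition of~$\Can$ into cones. Families are taken
modulo the splitting rule
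\[ (u,g,u')\ \sim\ (u0,g,u'0),\ (u1,\theta(g),u'1), \]
and are multiplied by $(u',h,u'')(u,g,u')=(u,hg,u'')$. This is the
group~$V_\phi(G)$ of~\cite{WWZZ} for the injective wreath recursion
$\phi(g)=(g,\theta(g))$.

\begin{thm}[Wu--Wu--Zhao--Zhou~\cite{WWZZ}]\label{thm:wwzz}
The group~$V(G,\theta)$ is boundedly acyclic. If $G$ is finitely generated
or finitely presented, then so is~$V(G,\theta)$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rearrangement groups with prescribed local actions}\label{sec:K}

A \emph{list} is a non-empty countable family
$\cL=(\bA_j)_{j\in J}$ of local actions $\bA_j=(A_j,\Omega_j)$. We always
adjoin a further index~$o$, called \emph{neutral}, with $A_o=\Z/2$ acting
freely on a set~$\Omega_o$ with two elements. We fix a list throughout
Sections~\ref{sec:K}--\ref{sec:fp}.

\subsection{Diagrams and expansions}

Enumerate the orbits of ordered pairs of distinct points of all
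the~$\Omega_j$, $j\in J\cup\{o\}$, by a finite or infinite sequence
$c=1,2,\dots$, and choose representatives~$(\omega_c^-,\omega_c^+)$
in~$\Omega_{j(c)}$. Put $j(-c):=j(c)$ and $\omega_{-c}^\pm:=\omega_c^\mp$.
We order these \emph{colours} by
\[ 1<2<\dots<-2<-1, \]
so that $c\mapsto-c$ reverses the order.

\begin{defi}[Diagram]
A \emph{diagram} is a tree with finitely many vertices, whose edges may have
loose ends, together with the following data. Each vertex~$v$ has a
\emph{type}~$j\in J\cup\{o\}$ and a free transitive right
$A_j$-set~$\Fr(v)$ of \emph{frames}. Each frame~$\varphi$ comes with a
bijection from~$\Omega_j$ to the set of edges at~$v$, such that
$(\varphi a)(\omega)=\varphi(a\omega)$.

An \emph{isomorphism} of diagrams is a type-preserving isomorphism of trees
together with compatible equivariant bijections of the sets of frames.
Edges with a loose end are \emph{free}. The \emph{valence} of a vertex is
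the number of its non-free edges. The diagram with one edge and no vertex is
denoted by~$\Delta_\emptyset$.
\end{defi}

\begin{construction}[Expansion]
A \emph{slot} of a diagram is a pair~$(e,c)$ of an oriented edge and a
colour, where $(e,c)$ is identified with~$(\bar e,-c)$ for the reversed
edge~$\bar e$. To \emph{expand} this slot, subdivide~$e$ into $e^-$ followed
by~$e^+$. The new vertex~$v$ has type~$j(c)$ and $\Fr(v)=A_{j(c)}$. Its
\emph{base frame}~$1$ sends $\omega_c^\pm$ to~$e^\pm$, and it sends the other
points of~$\Omega_{j(c)}$ to new free edges. This does not depend on the
representative of the slot.

All other slots persist: We identify $(e,c')$ with~$(e^-,c')$ if~$c'<c$, and
with~$(e^+,c')$ if~$c'>c$. The remaining slots of the new diagram are the
\emph{children} of~$(e,c)$. These are the slots~$(e^-,c')$ with~$c'\geq c$,
the slots~$(e^+,c')$ with~$c'\leq c$, and all slots on the new free edges.
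\end{construction}

A rule of this kind for subdividing intervals occurs among Brothier's
forest-skein presentations~\cite{Brothier}.

Expansions of two distinct slots commute. This is clear on distinct edges.
For $(e,c)$ and~$(e,c')$ with~$c<c'$, both orders cut~$e$ into three edges,
with the vertex of colour~$c$ first. In both orders, an old slot of
colour~$d$ moves to the first, second or third edge according to whether
$d<c$, $c<d<c'$ or~$c'<d$. Likewise, the children of~$(e,c)$ on these edges
are the slots with $d\geq c$ on the first and $d\leq c$ on the second edge,
and those of~$(e,c')$ are the slots with $d\geq c'$ on the second and
$d\leq c'$ on the third edge.

Thus the slots of a diagram~$\Delta$ and their descendants form a forest.
The diagrams obtained from~$\Delta$ by finitely many steps, which we call
\emph{expansions of~$\Delta$}, correspond to the finite subsets of this
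forest that are closed under taking parents. They form a directed system.
Let $\cT(\Delta)$ be the union of their vertex sets. It inherits types,
frames, segments~$[x,y]$ and medians. For a finite set~$F$, the
\emph{components} of~$\cT(\Delta)\setminus F$ are the classes of the relation
$[x,y]\cap F=\emptyset$. The components of~$\cT(\Delta)\setminus\{v\}$ are
the \emph{branches} at~$v$. They form a set~$\Br(v)$, which we identify with
the set of edges at~$v$.

An isomorphism of diagrams maps slots to slots, and hence extends to their
expansions. Each slot has a unique representative with positive colour, and
its children are indexed by a set that depends only on this colour. The
extension respects this indexing, as well as the base frames of the new
vertices; we say that it is \emph{canonical} below each slot.

\begin{defi}[Rearrangement group]
A \emph{rearrangement} $\cT(\Delta)\to\cT(\Delta')$ is a map on vertices and
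frames that is induced by an isomorphism from an expansion of~$\Delta$ to an
expansion of~$\Delta'$. We put $\cT:=\cT(\Delta_\emptyset)$. The countable
group of rearrangements~$\cT\to\cT$ is denoted by~$K=K(\cL)$.
\end{defi}

Rearrangements are closed under composition because the expansions are
directed. Let $X\subset\cT$ be the set of neutral vertices. Between any two
vertices~$x\neq y$ there are vertices of all types; the component
of~$\cT\setminus\{x,y\}$ that contains them is denoted by~$\cT(x,y)$. An
automorphism of~$\cT$ (always understood to act on the frames as well) is
\emph{supported in~$U$} if it fixes all vertices outside~$U$ and their
frames. Automorphisms with disjoint supports commute.

\subsection{Charts and transitivity}

A \emph{chart} is a diagram~$\Delta$ together with a rearrangement
$\cT(\Delta)\to\cT$, taken up to isomorphism of~$\Delta$. We view its
vertices as vertices of~$\cT$. The group~$K$ acts on the charts. Two charts
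lie in the same orbit if and only if their diagrams are isomorphic, and the
stabiliser of a chart is~$\Aut(\Delta)$.

A \emph{contraction} at a vertex~$v$ of type~$j$ consists of a positive
colour~$c$ with~$j(c)=j$ and a frame~$\varphi\in\Fr(v)$ such that all edges
at~$v$ other than~$\varphi(\omega_c^\pm)$ are free. Deleting $v$ and these
other edges, and merging the two edges~$\varphi(\omega_c^\pm)$, gives a new
chart. The old chart is its expansion at a slot of colour~$c$, with base
frame~$\varphi$. By the choice of the colours, \emph{every vertex of valence
at most~$2$ has a contraction}.

A non-empty finite median-closed set~$F\subset\cT$ defines a
diagram~$\Delta_F$: It has vertex set~$F$, the frames are those of~$\cT$,
and the branches that miss~$F$ become free edges. There is a chart with
diagram~$\Delta_F$ that is the identity on~$F$ and its frames. Indeed, start
with an expansion of~$\Delta_\emptyset$ that contains~$F$ and successively
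contract the leaves outside~$F$. The remaining vertices outside~$F$ have
valence~$2$, as $F$ is median-closed, and can be contracted as well.
Consequently:
\begin{equation}\label{eq:hom}
\text{every isomorphism $\Delta_F\to\Delta_{F'}$ extends to an element
of~$K$.}
\end{equation}

\begin{lemma}\label{lem:trans}
The action of~$K$ on~$\cT$ has the following properties.
\begin{enumerate}
\item It is transitive on the vertices of each type. If $v$ has type~$j$ and
$\varphi\in\Fr(v)$, then the homomorphism $K_v\to A_j$ defined by~$\varphi$
has a section, for which there is an $A_j$-equivariant map
$\lambda\colon\Omega_j\to X$ with $\lambda(\omega)$ in the
branch~$\varphi(\omega)$.
\item For each~$p$, it is transitive on the tuples $(x_0,\dots,x_p)$ of
distinct neutral vertices that lie on a segment in this order.
\item Let $g\in K$ fix a finite set~$F$ of vertices and their frames, and
let $U$ be a component of~$\cT\setminus F$. The map that is~$g$ on~$U$ and
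the identity elsewhere lies in~$K$.
\item If $x,y\in X$ lie strictly between $v$ and~$z$, then some~$t\in K$
supported in~$\cT(v,z)$ maps $x$ to~$y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The transitivity statements follow from~\eqref{eq:hom}.

\emph{Ad~1.} The section is the stabiliser of a chart with
diagram~$\Delta_{\{v\}}$. Fix a colour~$c$ with~$j(c)=o$, orient the edges
away from~$v$, and let $\lambda(\omega)$ be the vertex created by the
slot~$(\varphi(\omega),c)$.

\emph{Ad~3.} Choose an expansion~$\Delta$ of~$\Delta_\emptyset$ that
contains~$F$, and represent~$g$ by an isomorphism of two expansions
of~$\Delta$. In both, keep only the steps that are performed in~$U$.

\emph{Ad~4.} Apply~\eqref{eq:hom} to $\{v,x,z\}$ and~$\{v,y,z\}$, with the
identity on the frames of $v$ and~$z$, and then use part~3.
\end{proof}

\subsection{Stabilisers}

A \emph{neighbourhood} of~$v\in\cT$ is a component of~$\cT\setminus E$ that
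contains~$v$, where $E$ is finite. Let $\widehat K=\widehat K(\cL)$ be the
group of those automorphisms of~$\cT$ that agree, on some neighbourhood of
each vertex, with an element of~$K$.

\begin{prop}\label{prop:stab}
Let $K\leq\Gamma\leq\widehat K$ and let $F\subset\cT$ be non-empty, finite
and median-closed. The subgroup~$N_F\leq\Gamma$ that fixes the vertices
in~$F$ and their frames lies in the class~$\cZ$.
\end{prop}

\begin{proof}
Let $N_F^0$ be the normal subgroup of elements that are trivial on a
neighbourhood of each vertex in~$F$.

\emph{The quotient is abelian.} Let $v\in F$ and $\omega\in\Br(v)$. In an
expansion containing~$v$, let $e$ be the edge of~$\omega$ oriented away
from~$v$, and call $(e,1)$ the \emph{first slot}. It persists until it is
expanded, and is then succeeded by one of its children. So the possible
first slots form a sequence $\sigma_0,\sigma_1,\dots$, creating vertices
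$w_0,w_1,\dots$. All vertices of~$\cT(v,w_k)$ descend from~$\sigma_k$. Every
neighbourhood of~$v$ contains almost all~$w_k$, because every finite set is
contained in an expansion.

Near~$v$, an element~$g\in N_F$ is given by an isomorphism of two expansions
that contain~$v$. This isomorphism maps the first slot to the first slot.
Thus there is an integer~$m_{v,\omega}(g)$ with
$g(w_k)=w_{k+m_{v,\omega}(g)}$ for all large~$k$, and $m_{v,\omega}$ is a
homomorphism. If $m_{v,\omega}(g)=0$, then the isomorphism fixes
some~$\sigma_k$ and so is trivial on~$\cT(v,w_k)$. Moreover, all but finitely
many edges at~$v$ are free in both expansions, and the isomorphism is
trivial on their branches. Hence the common kernel of the~$m_{v,\omega}$
is~$N_F^0$.

\emph{Commuting $\Z$-conjugates.} Let $H\leq N_F^0$ be finitely generated.
It is trivial on a neighbourhood of each vertex of~$F$, so it acts
non-trivially on only finitely many components~$U$ of~$\cT\setminus F$.
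For each of them, we claim that there are neutral vertices $v',x,y,z'\in U$,
in this order on a segment, such that $\cT(v',z')\subset U$ and $H|_U$ is
supported in~$\cT(x,y)$.

If $U=\cT(v,z)$ with $v,z\in F$, choose $v',x$ close to~$v$ and $y,z'$ close
to~$z$ on~$[v,z]$. Otherwise $U$ is a branch at some~$v\in F$, and $H$ is
trivial on~$\cT(v,w)$ for some~$w\in U$. Choose a non-neutral vertex~$u$
between $v$ and~$w$, and a vertex~$z$ in a third branch at~$u$. Now take
$v',x$ between $v$ and~$u$, and $y,z'$ between $u$ and~$z$.

By Lemma~\ref{lem:trans}.4, some $t_U\in K$ supported in~$\cT(v',z')$ maps
$x$ to~$y$. The translates of~$\cT(x,y)$ under the powers of~$t_U$ are
pairwise disjoint. The product~$t$ of the~$t_U$ lies in~$N_F^0$ and
satisfies $[H,t^kHt^{-k}]=1$ for all~$k\geq1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded cohomology of rearrangement groups}\label{sec:coh}

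We view each~$A_j$ as a subgroup of~$K$ via Lemma~\ref{lem:trans}.1. The
goal of this section is the following computation.

\begin{thm}\label{thm:coh}
Let $K\leq\Gamma\leq\widehat K$ and $n\geq1$. There is a bi-Lipschitz
isomorphism
\[ \HH^n_b(\Gamma)\cong\HH^n\Bigl(\bprod_{j\in J}D(\bA_j)\Bigr). \]
It identifies the restriction to~$A_j$ with the projection
to~$\cH^n(\bA_j)$, followed by the map $\cH^n(\bA_j)\to\HH^n_b(A_j)$ that is
induced by $C^{\geq2}(\Omega_j)\subset C^\bullet(\Omega_j)$.
\end{thm}

\subsection{Chains modulo aligned chains}

For a set~$Z$, let $C_\bullet(Z)$ be the real oriented chain complex of the
full simplex on~$Z$, with the $\ell^1$-norm; its dual is~$C^\bullet(Z)$. Let
$C_{\geq2}(Z)$ be its quotient by the $1$-skeleton. Following~\cite{BM}, a
simplex is \emph{aligned} if its vertices lie on a segment. The aligned
simplices span a subcomplex $P_\bullet\subset C_\bullet(X)$. Put
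\[ Q_\bullet:=\bigoplus_{v\in\cT\setminus X}C_{\geq2}\bigl(\Br(v)\bigr), \]
again with the $\ell^1$-norm. Each non-neutral vertex~$v$ gives a projection
$X\to\Br(v)$. A simplex of dimension at least~$2$ has non-degenerate image
for at most one~$v$, namely the median of any three of its vertices, and for
no~$v$ if it is aligned. So the sum of the projections is a
$\widehat K$-equivariant chain map of norm at most~$1$,
\[ \pi\colon C_\bullet(X)/P_\bullet\to Q_\bullet. \]

\begin{lemma}\label{lem:cone}
The mapping cone of~$\pi$ has a contraction that is bounded in each degree.
\end{lemma}

\begin{proof}
Call a finite median-closed set~$Y\subset\cT$ a \emph{model} if $|Y|\geq2$
and no two non-neutral vertices are adjacent in~$\Delta_Y$. Any $k\geq2$
vertices lie in a model with at most $4k$ elements. Let $P_Y$ be the aligned
subcomplex of~$C_\bullet(X\cap Y)$. For $v\in Y\setminus X$, let
$Y_v\subset X$ be the set of neighbours of~$v$ in~$\Delta_Y$, viewed also as
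a subset of~$\Br(v)$. Then $\pi$ restricts to
\[ \pi_Y\colon C_\bullet(X\cap Y)/P_Y\to
   Q_Y:=\bigoplus_{v\in Y\setminus X}C_{\geq2}(Y_v). \]

We show that $\pi_Y$ is a quasi-isomorphism. Filter~$P_Y$ by the length of
the segment spanned by a simplex. If $x,y\in X\cap Y$ have $k\geq1$ points
of~$X\cap Y$ strictly between them, then the simplices spanning~$[x,y]$
contribute a shifted augmented chain complex of a $(k-1)$-simplex, which is
exact. So $P_Y$ has the homology of the graph~$\mathcal G$ formed by the
remaining simplices. This graph arises from the tree on~$Y$ by replacing the
star of each~$v\in Y\setminus X$ by the complete graph~$\mathcal G_v$
on~$Y_v$. It is connected and
$\HH_1(\mathcal G)=\bigoplus_v\HH_1(\mathcal G_v)$. Therefore the inclusions
$Y_v\subset X\cap Y$ induce a quasi-isomorphism
$Q_Y\to C_\bullet(X\cap Y)/P_Y$. It is a right inverse of~$\pi_Y$.

Thus the cone of~$\pi$ is the union of the exact subcomplexes
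$\operatorname{Cone}(\pi_Y)$. We construct a contraction~$h$ by induction on
the degree~$n$, together with constants $s_n$ and~$c_n$, such that for each
basis element~$\sigma$ of degree~$n$, the chain~$h\sigma$ has norm at
most~$c_n$ and is carried by a model with at most $s_n$ elements. The cycle
$\sigma-h\partial\sigma$ has bounded norm and is carried by a model of
bounded size, since $\partial\sigma$ has boundedly many terms. Models of
bounded size give only finitely many finite-dimensional complexes
$\operatorname{Cone}(\pi_Y)$, up to isometry. So this cycle has a
filling~$h\sigma$ of bounded norm in the same model.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coh}}

Let $P^\bullet$ and $Q^\bullet$ be the dual complexes. We first claim that
$\HH^*_b(\Gamma;P^\bullet)$ is~$\R$, concentrated in degree~$0$.

By Lemma~\ref{lem:trans}.2, the module~$P^p$ is a direct summand
of~$\ell^\infty(\Gamma/\Lambda_p)$, where $\Lambda_p$ is the pointwise
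stabiliser of an aligned set~$F$ of $p+1$ neutral vertices. The group~$N_F$
has index at most~$2$ in~$\Lambda_p$. So $\Lambda_p$ is boundedly acyclic
(Proposition~\ref{prop:stab}), and $\HH^q_b(\Gamma;P^p)=0$ for~$q>0$. An
invariant element of~$P^p$ is constant on the tuples listed in their order
along a segment. Reversing such a tuple has sign~$(-1)^{p(p+1)/2}$. Hence
$(P^p)^\Gamma$ is~$\R$ for $p\equiv0,3\pmod4$ and zero otherwise. The
differential from degree~$4k+3$ to degree~$4k+4$ is multiplication by
$\sum_{i=0}^{4k+4}(-1)^i=1$. This proves the claim.

The dual of~$C_\bullet(X)/P_\bullet$ is the kernel of
$C^\bullet(X)\to P^\bullet$. By the claim, the long exact sequence and
Lemma~\ref{lem:cone}, the dual of~$\pi$ induces isomorphisms
\[ \HH^n_b(\Gamma;Q^\bullet)\cong\HH^n_b\bigl(\Gamma;C^\bullet(X)\bigr)
   \cong\HH^n_b(\Gamma)\qquad(n\geq1). \]

For $j\in J$, let $v_j$ be the vertex used to embed~$A_j$. By
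Lemma~\ref{lem:trans}.1, $Q^\bullet$ is the $\ell^\infty$-product of the
complexes induced from the $\Gamma_{v_j}$-complexes~$C^{\geq2}(\Omega_j)$.
Consider
\[ \CC_b(\Gamma;Q^\bullet)\longrightarrow
   \bprod_j\CC_b\bigl(\Gamma_{v_j};C^{\geq2}(\Omega_j)\bigr)
   \longleftarrow\bprod_jD(\bA_j). \]
The first map is a quasi-isomorphism by the Eckmann--Shapiro lemma, whose
homotopies have bounds depending only on the degree. The second map is the
inflation along the epimorphisms $\Gamma_{v_j}\to A_j$. Their kernels lie
in~$\cZ$ by Proposition~\ref{prop:stab}, and $C^p(\Omega_j)$ is a direct
summand of~$\ell^\infty(\Omega_j^{p+1})$ via alternation. So
Lemma~\ref{lem:infl} applies for each~$p$, and the second map is a
quasi-isomorphism too. With Remark~\ref{rem:omt}.1, we obtain the desired
isomorphism.

In cohomology, the inverse of the inflation is the restriction to the
sections~$A_j$. For the map~$\lambda$ of Lemma~\ref{lem:trans}.1, the
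composition $\pi\circ\lambda_*$ is the quotient map
from~$C_\bullet(\Omega_j)$ onto the summand~$C_{\geq2}(\Br(v_j))$. This
gives the last statement. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite generation}\label{sec:fg}

Theorem~\ref{thm:coh} allows us to enlarge~$K$ inside~$\widehat K$. This
leaves enough room for the wreath product argument of B.~H.~Neumann and
H.~Neumann~\cite{NN}.

\begin{thm}\label{thm:fg}
There is a $3$-generated group~$\Gamma$ with $K\leq\Gamma\leq\widehat K$.
\end{thm}

A \emph{neutral branch} is a branch at a neutral vertex.

\begin{lemma}\label{lem:shift}
For each neutral branch~$b$ there are a neutral branch~$b'$, containing $b$
and its base vertex, and an element~$s\in K$ supported in~$b'$ with the
following properties: The sets~$s^kb$, $k\in\Z$, are pairwise disjoint, and
if $g_0,g_1,\ldots\in\widehat K$ are supported in~$b$, then
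$\prod_{k\geq0}s^kg_ks^{-k}$ lies in~$\widehat K$.
\end{lemma}

\begin{proof}
As $K$ is transitive on the neutral branches, one example suffices.
Expand~$\Delta_\emptyset$ once, creating a neutral vertex~$y$. Let $b'$ be a
branch at~$y$ and let $e$ be its edge, oriented away from~$y$. Expanding the
last slot~$(e,-1)$, then the last slot of~$e^+$, and so on, creates vertices
$w_0,w_1,\dots$. Contract~$w_0$ in the expansion with vertices $y,w_0,w_1$.
The result is isomorphic to the expansion with vertices~$y,w_0$, by an
isomorphism that matches the base frames. This defines an element~$s\in K$
supported in~$b'$ with $s(w_k)=w_{k+1}$ for all~$k\geq0$.

There is a non-neutral vertex between $w_0$ and~$w_1$, so $\cT(w_0,w_1)$
contains a neutral branch~$b$ and its base vertex. Then
$s^kb\subset\cT(w_k,w_{k+1})$ for~$k\geq0$, which gives disjointness. Each
vertex~$v$ lies in an expansion, so some~$w_k$ separates it from all~$s^mb$
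with~$m\geq k$. Thus the infinite product agrees with a finite subproduct on
a neighbourhood of~$v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Let $b$ be a branch at~$x\in X$, and let $R=\{r_1,r_2,\dots\}$ be the group
of elements of~$K$ supported in~$b$. Apply Lemma~\ref{lem:shift} to~$b$ to
obtain $b'$ and~$s$, and then to~$b'$ to obtain a second element~$t$. Put
\[ u_0:=s,\qquad u_n:=\prod_{k\geq0}s^kr_ns^{-k}\quad(n\geq1),\qquad
   f:=\prod_{n\geq0}t^{2^n}u_nt^{-2^n}. \]
These elements lie in~$\widehat K$, and $u_nu_0u_n^{-1}u_0^{-1}=r_n$. The
conjugate $f_n:=t^{-2^n}ft^{2^n}$ agrees with~$u_n$ on~$b'$ and is supported
in the union of the sets~$t^{2^m-2^n}b'$. For $n\geq1$, the equation
$2^m-2^n=2^{m'}-1$ forces $m=n$ and~$m'=0$. Hence the supports of $f_n$
and~$f_0$ meet only in~$b'$, and $f_nf_0f_n^{-1}f_0^{-1}=r_n$. So
$R\leq\langle f,t\rangle$.

Let $a\in K_x$ exchange the two branches at~$x$. By Lemma~\ref{lem:trans}.3,
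$K_x=\langle R,a\rangle$. Since $K$ is $2$-transitive on~$X$, the
subgroup~$K_x$ is maximal. The element~$t\in K$ moves~$x\in b'$. Therefore
$\Gamma:=\langle f,t,a\rangle$ contains~$K$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite presentation}\label{sec:fp}

\begin{thm}\label{thm:fp}
Let $\cL$ be a finite list of local actions of finite type.
\begin{enumerate}
\item The group~$K$ is finitely presented.
\item Suppose in addition that, for all $j$ and~$k$, the group~$A_j$ acts
on~$\Omega_j^k$ with finitely many orbits and finitely generated
stabilisers. Then the pointwise stabiliser~$K_F$ of each non-empty finite
median-closed set~$F\subset\cT$ is finitely generated.
\end{enumerate}
\end{thm}

We use a cube complex of the kind introduced by Farley~\cite{Farley} and
discrete Morse theory~\cite{BestvinaBrady}, as in~\cite{BF}. Part~1 makes no
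assumption on the orbits of triples, which will matter in
Section~\ref{ss:three}.

\subsection{The complex of charts}

Let $\cX$ be the following cube complex. Its $0$-cells are the charts. For
each chart and each finite set~$S$ of its slots there is a cube, whose
corners are the expansions at the subsets of~$S$. The \emph{height} of a
chart is its number of vertices. The group~$K$ acts on~$\cX$ and preserves
the height.

\begin{lemma}\label{lem:sc}
The complex~$\cX$ is simply connected.
\end{lemma}

\begin{proof}
Any two charts have a common expansion, so $\cX$ is connected. A descending
edge followed by an ascending edge can be cancelled, or be replaced across a
square by an ascending edge followed by a descending one. So each loop is
homotopic to the difference of two ascending paths with the same endpoints.
These paths create the same vertices, so they expand the same slots, in two
orders that are compatible with ancestry. Such orders differ by
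transpositions of consecutive incomparable slots, and each transposition is
realised by a square.
\end{proof}

The edges of~$\cX$ with top~$\Delta$ correspond to the contractions
of~$\Delta$, and a cube with top~$\Delta$ is determined by its edges
at~$\Delta$. So the \emph{descending link} of~$\Delta$ is a simplicial
complex on the set of contractions. We say that two vertices of a diagram
are \emph{close} if they are equal or adjacent. The next argument is a
variant of the criterion for grounded complexes in~\cite{BF}.

\begin{lemma}\label{lem:link}
Let $v_1,v_2,v_3$ be vertices of valence at most~$2$ in a chart~$\Delta$,
such that no vertex of valence at most~$2$ is close to two of them. Then the
descending link of~$\Delta$ is simply connected. The same holds for the full
subcomplex of contractions at vertices outside a set~$F$, provided that
$v_1,v_2,v_3\notin F$.
\end{lemma}

\begin{proof}
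Let $\sigma$ be a simplex, and let $\kappa$ be a contraction at a
vertex~$v$ that is not close to any vertex contracted by~$\sigma$. In the
bottom chart of the cube of~$\sigma$, the slots to be expanded do not lie on
edges at~$v$. So $\kappa$ can be applied to this chart without affecting
them, and $\sigma\cup\{\kappa\}$ is a simplex.

Choose contractions~$\kappa_i$ at the~$v_i$. They span a triangle~$\tau$.
For a simplex~$\sigma$ of dimension at most~$1$, let $\tau_\sigma$ consist of
those~$\kappa_i$ for which $v_i$ is not close to a vertex contracted
by~$\sigma$. Then $\tau_\sigma$ is non-empty, $\sigma\cup\tau_\sigma$ is a
simplex, and $\tau_\sigma\subset\tau_{\sigma'}$ for
$\sigma'\subset\sigma$. Choose $g_\sigma\in\tau_\sigma$. Each $0$-cell~$u$ is
joined to~$g_u$, so the link is connected. For an edge~$uu'$, the path
$g_u,u,u',g_{u'}$ is homotopic to the path $g_u,g_{uu'},g_{u'}$ in~$\tau$,
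through the simplices $\{u,g_u,g_{uu'}\}$, $\{u,u',g_{uu'}\}$ and
$\{u',g_{uu'},g_{u'}\}$. Hence every loop can be homotoped into~$\tau$. The
same argument applies to the subcomplex.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fp}}

For a vertex~$v$ of type~$j$ in a diagram~$\Delta$, let $A(v)$ be the group
of automorphisms of~$\Fr(v)$ that fix the non-free edges at~$v$. It is
isomorphic to the stabiliser in~$A_j$ of a $k$-tuple, where $k$ is the
valence of~$v$. The product~$\prod_vA(v)$ has finite index
in~$\Aut(\Delta)$. The stabiliser of a contraction at~$w$
contains~$\prod_{v\neq w}A(v)$ with finite index.

\emph{Ad~1.} Let $\cX_0$ be the full subcomplex on the charts whose vertices
form a path with at most six vertices, possibly empty. This set of charts is
closed under contraction. Every other chart satisfies the hypothesis of
Lemma~\ref{lem:link}: If it is not a path, take three leaves; otherwise take
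the first, fourth and seventh vertex. We obtain~$\cX$ from~$\cX_0$ by adding
the other charts in the order of their heights, and each of them cones off
its descending link. By Lemma~\ref{lem:sc}, $\cX_0$ is simply connected.

All valences in~$\cX_0$ are at most~$2$, and there are finitely many
colours. The finite type assumption therefore shows that $K$ has finitely
many orbits of cubes in~$\cX_0$ and that the groups~$A(v)$ that occur are
finitely generated. So the edge stabilisers are finitely generated. By
Brown's theorem~\cite{Brown}, a group with such an action is obtained from
the free product of finitely many stabilisers of $0$-cells by adding
finitely many generators and relations. Hence $K$ has a presentation with
finitely many generators, whose relations are, with finitely many
exceptions, the relations of finitely many subgroups of the form~$A(v)$.

Each such~$A(v)$ lies in a finitely presented subgroup of~$K$. Indeed,
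successively contracting the leaves other than~$v$ produces a chart with the
single vertex~$v$. It is fixed by~$A(v)$, and its stabiliser is a copy
of~$A_j$. Add a finite presentation of this copy to the presentation of~$K$,
together with finitely many relations that express the new generators in the
old ones and the generators of~$A(v)$ in the new ones. The relations
of~$A(v)$ are then redundant. Thus $K$ is finitely presented.

\emph{Ad~2.} Let $\cX_F$ be the full subcomplex on the charts whose vertex
set contains~$F$. It is connected, by the existence of common expansions. At
least half of the vertices of a finite tree have valence at most~$2$, and
each of these has at most two neighbours. So there is an~$m$ such that every
chart of height greater than~$m$ has three vertices outside~$F$ as in
Lemma~\ref{lem:link}. Thus the part of~$\cX_F$ of height at most~$m$ is
connected. By the additional assumption, $K_F$ acts on it with finitely many
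orbits of cells and finitely generated stabilisers of $0$-cells. Hence $K_F$
is finitely generated. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local actions with a single class}\label{sec:spheres}

\begin{thm}\label{thm:spheres}
For each $n\geq2$ there is a local action~$\bS_n$ of finite type such that
$\cH^n(\bS_n)\cong\R$ and $\cH^k(\bS_n)=0$ for all~$k\neq n$.
\end{thm}

We already have~$\bS_2$ (Example~\ref{ex:three}). We show how to raise the
degree by two, and then construct~$\bS_3$.

\subsection{Raising the degree by two}

Let $(B,I)$ be as in Section~\ref{ss:V}. For a countable group~$G$, consider
the restricted permutational wreath product
\[ G\wr_{I\times I}(B\times B)
   =\Bigl(\bigoplus_{I\times I}G\Bigr)\rtimes(B\times B). \]
Let $\bW(G)$ be its action on~$I\sqcup I$, where each factor~$B$ acts on one
copy of~$I$.

\begin{prop}\label{prop:two}
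We have $\cH^n(\bW(G))=0$ for~$n\leq2$ and
$\cH^n(\bW(G))\cong\HH_b^{n-2}(G)$ for~$n\geq3$. If $G$ is finitely
presented, then $\bW(G)$ has finite type.
\end{prop}

\begin{proof}
The pointwise stabiliser of a finite set $E\sqcup F\subset I\sqcup I$ is
\[ G\wr_{I\times I}(B_E\times B_F)=G^{E\times F}\times\Lambda,\qquad
   \Lambda:=G\wr_{(I\times I)\setminus(E\times F)}(B_E\times B_F). \]
The normal subgroup $G\wr_{(I\setminus E)\times I}B_E^0$ of~$\Lambda$ has
commuting $\Z$-conjugates: In the first coordinate, each finitely generated
subgroup is supported in a clopen set that misses~$E\cup\{0^\infty\}$, and
$B_E^0$ displaces such sets. The quotient is the product of the abelian
group~$B_E/B_E^0$ and $G\wr_{E\times(I\setminus F)}B_F$, which lies in~$\cZ$
for the same reason. So $\Lambda$ is boundedly acyclic.

We apply Lemma~\ref{lem:ss}. There are two orbits of points and three orbits
of $2$-element subsets. Two points in the same copy of~$I$ can be exchanged,
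and two points in different copies cannot. So the row~$q=0$ is the exact
complex $\R\to\R^2\to\R$. For $q>0$, only the mixed pairs contribute, and
they give $E_1^{2,q}\cong\HH^q_b(G)$.

By Cornulier's theorem~\cite{Cornulier}, $G\wr_ZH$ is finitely presented if
$G$ and~$H$ are finitely presented, the point stabilisers of~$H$ are
finitely generated, and $H$ has finitely many orbits on~$Z\times Z$. This
applies to $H=B\times B$ and $Z=I\times I$. The stabilisers above are
finitely generated, because $B_E\times B_F$ is finitely generated and has
finitely many orbits on~$I\times I$.
\end{proof}

\subsection{A self-embedding}

For the rest of this section, let $L$ be the rearrangement group of the list
that consists of $\bS_2$ and~$(B,I)$, and let $X$ be its set of neutral
vertices. By the previous sections:
\begin{itemize}
\item The group~$L$ is finitely presented, $\HH^2_b(L)\cong\R$, and
$\HH^n_b(L)=0$ in all other positive degrees.
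\item It acts $2$-transitively on~$X$. The stabilisers of points and of
ordered pairs are finitely generated and boundedly acyclic.
\end{itemize}
Let $X^+:=X\sqcup\{\infty\}$, where $L$ fixes~$\infty$.

\begin{lemma}\label{lem:theta}
There are an endomorphism~$\theta$ of~$L$ and an injection
$\iota\colon X^+\to X$ with $\iota(gy)=\theta(g)\iota(y)$ for all $g\in L$
and~$y\in X^+$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trans}.1, the action of~$B$ on~$I$ embeds into the action
of~$L$ on~$X$. So it suffices to find a homomorphism $L\to B$ and an
equivariant injection $X^+\to I$. To this end we encode~$\cT$ by binary
words.

At a vertex of type~$(B,I)$, index the edges by~$I$ via the base frame.
There are finitely many colours; let $m$ exceed the lengths of all the
words~$\omega_c^\pm$ for this type. We make the forest of slots locally
finite by defining a rooted tree with the following nodes.
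\begin{itemize}
\item The successors of the root are the slots of~$\Delta_\emptyset$.
\item The successors of a slot are the vertex~$v$ that it creates, which is a
terminal node, and its children. If $v$ has type~$(B,I)$, then we omit the
children on edges indexed by words of length at least~$m$, and we add
\emph{bundles}~$(v,w)$ for all words~$w$ of length~$m$.
\item The successors of a bundle~$(v,w)$ are the bundles $(v,w0)$
and~$(v,w1)$ and the slots on the edge indexed by~$w$.
\end{itemize}
The \emph{kind} of a node is ``root'', ``vertex'', ``bundle'', or the
positive colour of a slot. Each non-terminal node has finitely many, and at
least two, successors. They are indexed by a set that depends only on the
kind. For each kind, fix a partition of~$\Can$ into cones that is indexed by
this set. Concatenation of the corresponding words assigns a cone to each
node, which is partitioned by the cones of its successors. Let $\kappa(v)$
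be the word of the vertex~$v$. Every node lies above a vertex, so the cones
of the vertices have dense union.

Let $g\in L$ be given by an isomorphism $\Delta\to\Delta'$ of expansions. At
each vertex~$v$ of~$\Delta$ of type~$(B,I)$, it acts in the base frames by
some~$b_v\in B$. Let $n$ be large. Then $b_v$ acts by a prefix replacement
$w\mapsto w'$ on the cone of each word~$w$ of length~$n$, both words have
length at least~$m$, and all edges at~$v$ with prefix~$w$ are free
in~$\Delta$. The vertices of~$\Delta$, these bundles~$(v,w)$, and the
finitely many slots of~$\Delta$ that are not below these bundles give a
partition of~$\Can$. In the same way, $\Delta'$ and the bundles~$(gv,w')$
give a partition. The element~$g$ matches the two sets of nodes, preserves
their kinds and is canonical below each of them. So it defines an
element~$\beta(g)\in V$ with
\[ \beta(g)\bigl(\kappa(v)\xi\bigr)=\kappa(gv)\xi
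   \qquad\text{for all $v\in\cT$, $\xi\in\Can$.} \]
By density, this formula determines~$\beta(g)$, and $\beta$ is a
homomorphism.

Let $L$ act by $1\xi\mapsto1\beta(g)(\xi)$ on the cone of~$1$ and trivially
on the cone of~$0$. This is a homomorphism $L\to B$. The injection
$X^+\to I$ with $x\mapsto1\kappa(x)$ and $\infty\mapsto0$ is equivariant.
\end{proof}

\subsection{Degree three}\label{ss:three}

We look for a boundedly acyclic group whose point stabiliser has the bounded
cohomology of~$L$, and for which the last column in Lemma~\ref{lem:ss}
vanishes. Lemma~\ref{lem:theta} serves to keep the number of orbits of pairs
finite.

\begin{construction}
Let $A:=V(L,\theta)$. A \emph{labelling} is a finite family of
pairs~$(u,y)$, where the words~$u$ define a partition of~$\Can$ and
$y\in X^+$, modulo the splitting rule
\[ (u,y)\ \sim\ (u0,y),\ (u1,\iota(y)). \]
The group~$A$ acts on the labellings: The triple~$(u,g,u')$ sends $(u,y)$
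to~$(u',gy)$. Splitting does not change the number of labels~$\infty$. Let
$\Omega$ be the set of labellings with exactly one pair of the
form~$(u,\infty)$; we call $u0^\infty$ the \emph{pole} of such a labelling.
We set $\bS_3:=(A,\Omega)$.
\end{construction}

Let $\alpha$ be a point of~$\Omega$ or an ordered pair of distinct points,
written on a common partition. The \emph{class} of a cone is the $L$-orbit
of its label in~$X^+$ or~$X^+\times X^+$. A class is \emph{singular} if it
involves~$\infty$, and \emph{regular} otherwise. For points there is one
regular class. For pairs there are two, ``equal'' and ``distinct''. Since
$\iota$ is injective, a regular cone splits into two cones of the same
class. A singular cone splits into one cone of the same class and one
regular cone; for pairs, the latter is of class ``equal''
for~$(\infty,\infty)$ and of class ``distinct'' otherwise. We always assume
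that each singular cone has been split at least once. Then the number of
cones of each regular class that occurs can be increased at will.

\begin{lemma}\label{lem:orbits}
The group~$A$ is transitive on~$\Omega$ and has at most three orbits of
ordered pairs of distinct points. Any two points can be exchanged. If they
have the same pole, then they can be exchanged by an element that is trivial
near the pole.
\end{lemma}

\begin{proof}
Two points or pairs lie in the same orbit if they have the same number of
cones of each class. So the orbit depends only on the set of classes that
occur. For points there is one such set. For a pair with a common pole, it
consists of $(\infty,\infty)$, ``equal'' and ``distinct''. For a pair with
different poles, it consists of $(\infty,x)$, $(x,\infty)$, ``distinct'' and
possibly ``equal''. All these sets are symmetric. In the case of a common
pole, we can exchange the labels cone by cone, using the identity on the
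singular cone.
\end{proof}

For a pole~$p$ of~$\alpha$, let $L_p\leq L$ be the stabiliser of the label of
its singular cone. It is~$L$ if $\alpha$ has one pole, and the stabiliser of
a point of~$X$ if $\alpha$ has two poles.

\begin{lemma}\label{lem:germ}
The stabiliser~$A_\alpha$ is finitely generated. Reading off the labels at
the poles gives an epimorphism $A_\alpha\to\prod_pL_p$ with boundedly
acyclic kernel.
\end{lemma}

\begin{proof}
Let $\tau$ be a regular class, let $y\in\tau$, and let $L_\tau$ be the
stabiliser of~$y$. Choose $a\in L$ with $a\iota(y)=y$. Then
$\theta_\tau(h):=a\theta(h)a^{-1}$ defines an endomorphism of~$L_\tau$. For a
non-empty finite union~$U$ of cones of class~$\tau$, let $A_\alpha(U)$
consist of the elements of~$A_\alpha$ that are trivial outside~$U$. We claim
that
\begin{equation}\label{eq:local}
A_\alpha(U)\cong V(L_\tau,\theta_\tau).
\end{equation}
For each cone~$u$ of a partition of~$U$, choose $\gamma_u\in L$ that moves
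its label to~$y$. Extend this choice to all subcones by
$\gamma_{u0}:=\gamma_u$ and $\gamma_{u1}:=a\theta(\gamma_u)$. Then
$\gamma_u$ always moves the label of~$u$ to~$y$. So a triple~$(u,g,u')$
preserves~$\alpha$ if and only if $h:=\gamma_{u'}g\gamma_u^{-1}$ lies
in~$L_\tau$, and splitting replaces~$h$ by $h$ and~$\theta_\tau(h)$.
Identifying $U$ with~$\Can$ by prefix replacements gives~\eqref{eq:local}.
By Theorem~\ref{thm:wwzz}, $A_\alpha(U)$ is finitely generated and boundedly
acyclic.

Let $u_p$ be the singular cone of the pole~$p$. Each $g\in A_\alpha$
fixes~$p$, and near~$p$ it is given by a triple $(u_p0^k,h_p,u_p0^l)$
with~$h_p\in L_p$. The pairs $(h_p,l-k)$ define a homomorphism
$A_\alpha\to\prod_p(L_p\times\Z)$. The triples~$(u_p,h,u_p)$ show that the
map to~$\prod_pL_p$ is onto. The kernel of the full homomorphism consists of
the elements that are trivial near the poles. Let $U_\tau$ be the open set of
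points of~$\Can$ that lie in a cone of class~$\tau$ after some splitting. The
kernel is the product over~$\tau$ of the groups
$\bigcup_{U\subset U_\tau}A_\alpha(U)$, with $U$ compact and open. If $U_\tau$
is compact, then this group is boundedly acyclic by~\eqref{eq:local}.
Otherwise each~$U$ is properly contained in another~$U'$, and it is displaced
by the subgroup~$V\leq A_\alpha(U')$. Then the group has commuting
$\Z$-conjugates. Hence the kernel of $A_\alpha\to\prod_pL_p$ is an extension
of boundedly acyclic groups.

For finite generation, let $A^0_\alpha$ consist of the elements that are
given by a single triple~$(u_p,h_p,u_p)$ on each singular cone. It is the
product of the~$L_p$ and of at most two groups~\eqref{eq:local}, so it is
finitely generated. Splitting~$u_p$ has the same effect on the numbers of
cones of each class as splitting a suitable regular cone. So there is an
element~$t_p\in A_\alpha$ that contains the triple~$(u_p,1,u_p0)$ and is
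trivial on the other singular cone, if there is one. After multiplication by
powers of the~$t_p$, an element of~$A_\alpha$ is given by
$(u_p0^k,h_p,u_p0^k)$ near each pole, for a large~$k$. It is then conjugate
into~$A_\alpha^0$ by~$\prod_pt_p^k$. So $A_\alpha^0$ and the~$t_p$
generate~$A_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
By Theorem~\ref{thm:wwzz}, the group~$A$ is finitely presented and boundedly
acyclic. By Lemmas~\ref{lem:orbits} and~\ref{lem:germ}, the action~$\bS_3$
has finite type. In the spectral sequence of Lemma~\ref{lem:ss}, the first
column is~$\R$ in degree~$0$, and $E_1^{1,q}\cong\HH^q_b(L)$. The last column
vanishes, because exchanging elements act trivially on the bounded
cohomology of the stabiliser of a pair. Indeed, for different poles this
stabiliser is boundedly acyclic. For a common pole its bounded cohomology is
inflated from~$L$, and conjugation by an element that is trivial near the
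pole does not change the map to~$L$. The differential
$E_1^{0,0}\to E_1^{1,0}$ is an isomorphism. So only $E_1^{1,2}\cong\R$
survives, and $\bS_3$ is as required.

For $n\geq2$, we define inductively
\begin{equation}\label{eq:rec}
\bS_{n+2}:=\bW\bigl(K(\bS_n)\bigr),
\end{equation}
where $\bS_n$ is viewed as a list with one member. Theorems~\ref{thm:coh}
and~\ref{thm:fp} and Proposition~\ref{prop:two} complete the induction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups with prescribed bounded cohomology}\label{sec:real}

An $\ell^\infty$-product of exact complexes need not be exact. Infinite
lists therefore require the following uniformity.

\begin{lemma}\label{lem:uniform}
For each $k\in\N$ there is a constant~$c$ such that, for all $n\geq2k+4$,
every cocycle~$z$ of degree~$k$ in~$D(\bS_n)$ has a primitive of norm at
most~$c\|z\|$.
\end{lemma}

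\begin{proof}
The orbits of pairs of~$\bW(G)$ do not depend on~$G$, so we use the same
colours for all~$G$. A homomorphism $G\to G'$ induces a homomorphism of the
wreath products that is compatible with the identity of~$I\sqcup I$.
Inducing the sets of frames along it turns diagrams for~$\bW(G)$ into
diagrams for~$\bW(G')$, and this commutes with expansions. Thus
$\Phi(G):=K(\bW(G))$ is a functor. Also, $D(\bW(G))$ is a contravariant
functor of~$G$, with induced maps of norm at most~$1$.

Let $G:=\bigoplus_{m\geq2}K(\bS_m)$. For $n\geq2k+4$, the
recursion~\eqref{eq:rec} gives $\bS_n=\bW(\Phi^k(K(\bS_m)))$ with
$m=n-2k-2\geq2$. As $K(\bS_m)$ is a retract of~$G$, the complex~$D(\bS_n)$ is
a retract of the single complex $D(\bW(\Phi^k(G)))$, by maps of norm at
most~$1$. This complex is exact in degrees at most~$2k+2$, by
Theorem~\ref{thm:coh} and Proposition~\ref{prop:two}. Now
Remark~\ref{rem:omt}.2 provides the constant.
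\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:fg}]
Let $G$ be countable. Let $\cL$ consist of the action~$\bA_G$ of
Example~\ref{ex:three} and of $d_n$ copies of~$\bS_n$ for each~$n\geq2$,
where $\infty$ means countably many. By Theorem~\ref{thm:fg}, there is a
$3$-generated group~$\Gamma$ with $K(\cL)\leq\Gamma\leq\widehat K(\cL)$. It
contains~$G$ by Lemma~\ref{lem:trans}.1.

Fix $k\geq2$ and consider the product in Theorem~\ref{thm:coh}. By
Lemma~\ref{lem:uniform}, the product of all the factors~$D(\bS_n)$ with
$n\geq2k+4$ is exact in degree~$k$. So is~$D(\bA_G)$. The rest is a finite
direct sum of $\ell^\infty$-powers of the complexes~$D(\bS_n)$ with
$n<2k+4$. By Remark~\ref{rem:omt}.2 and Theorem~\ref{thm:spheres}, its
cohomology in degree~$k$ is~$\ell^\infty(d_k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{i:dim}]
The condition is necessary by Proposition~\ref{prop:dich}. It is sufficient
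by Theorem~\ref{i:fg}, as $\dim_\R\ell^\infty(\N)=|\R|$. There are continuum
many finitely generated groups, each of them embeds into a $3$-generated
group with the given sequence, and a countable group has only countably many
finitely generated subgroups. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:fp}]
By Higman~\cite{Higman}, some finitely presented group~$G$ contains a copy of
every finitely presented group. For this~$G$, the list~$\cL$ in the proof of
Theorem~\ref{i:fg} is finite and its members have finite type. So
$\Gamma:=K(\cL)$ is finitely presented by Theorem~\ref{thm:fp}. It
contains~$G$, and it has the required bounded cohomology by
Theorems~\ref{thm:coh} and~\ref{thm:spheres}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:isom}]
Let $\cL$ consist of the free action~$\bA$ of~$G$ on
$\Omega:=G\times\{1,2,3\}$, and let $\Gamma$ be given by
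Theorem~\ref{thm:fg}. The modules $C^0(\Omega)$ and~$C^1(\Omega)$ are direct
summands of modules of bounded functions on free $G$-sets, so they have no
bounded cohomology in positive degrees. Hence
$\HH^n_b(G;C^\bullet(\Omega)/C^{\geq2}(\Omega))=0$ for~$n\geq2$. By the long
exact sequence, $\cH^n(\bA)\to\HH^n_b(G)$ is surjective for~$n=2$ and
bijective for~$n\geq3$. By Theorem~\ref{thm:coh}, so is the restriction
$\HH^n_b(\Gamma)\to\HH^n_b(G)$.

The restriction does not increase the semi-norm. Conversely, let $z$ be a
bounded invariant $n$-cocycle on~$G$, with~$n\geq3$. We may assume that $z$
is alternating, since alternation preserves its class and does not increase
its norm. Pull~$z$ back to~$\Omega$ and transport it by frames to~$\Br(v)$,
for every non-neutral vertex~$v$. This does not depend on the frames and
gives a $\Gamma$-invariant cocycle in~$Q^n$. Its composition with~$\pi$ is an
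invariant cocycle in~$C^n(X)$ of norm at most~$\|z\|$, whose class restricts
to~$[z]$. Hence the restriction is isometric.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Dimensions of bounded cohomology}

The following is a general fact about ranges of bounded operators. The proof
uses Mycielski's method~\cite{Mycielski}.

\begin{prop}\label{prop:dich}
If $\Gamma$ is countable, then $\dim_\R\HH^n_b(\Gamma)$ is finite or equal
to~$|\R|$.
\end{prop}

\begin{proof}
The Banach space~$Z$ of bounded $n$-cocycles has at most $|\R|$ elements.
Suppose that $\HH^n_b(\Gamma)$ is infinite-dimensional. Let $E\subset Z$ be
the closure of the image of the unit ball of~$\CC_b^{n-1}(\Gamma)$. The
subspace $Z_0:=\bigcup_mmE$ contains the coboundaries. If $Z=Z_0+F$ with $F$
finite-dimensional, then Baire's theorem and the proof of the open mapping
theorem show that $\CC_b^{n-1}(\Gamma)\oplus F\to Z$ is onto, which is a
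contradiction. So $Z_0$ has infinite codimension.

Let $R_{k,m}\subset Z^k$ consist of the tuples with
$\sum_i\lambda_iz_i\in mE$ for some unit vector~$\lambda\in\R^k$. This set is
closed. It is nowhere dense: If $w_1,\dots,w_k$ are linearly independent
modulo $Z_0+\sum_i\R z_i$, then $(z_i+\varepsilon w_i)_i\notin R_{k,m}$ for
all~$\varepsilon\neq0$. So we can choose a binary tree of nested closed balls
in~$Z$, with radii tending to zero, such that the balls of level~$m$ are
disjoint and every product of $k\leq m$ distinct balls of level~$m$
misses~$R_{k,m}$. The limit points are continuum many cocycles that are
linearly independent modulo~$Z_0$.
\end{proof}

\end{document}
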